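# Representation dimension beyond the derived category, and its value for elementary abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ringel asked whether the representation dimension always equals the Oppermann dimension plus two. We show that it is not bounded by any function of the Oppermann dimension. It is unbounded on algebras of global dimension at most three, and a three-term tilting complex can change it arbitrarily. We also find commutative algebras of Loewy length $\ell$ and representation dimension exactly $2\ell-1$. Finally, we show that the modular group algebra of $(\mathbb Z/p)^n$ has representation dimension exactly $2n$ when $p\ge 2n$.

## 1. Introduction

Let $k$ be any field and $D=\operatorname{Hom}_k(-,k)$. Unless stated otherwise, algebras are finite-dimensional and modules are finitely generated right modules. The representation dimension $\operatorname{repdim}\Lambda$ is the least global dimension of $\operatorname{End}(M)$ over all modules $M$ with $\Lambda\oplus D\Lambda\in\operatorname{add}M$. We write $\operatorname{LL}$ for Loewy length.

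The Oppermann dimension $\operatorname{Odim}\Lambda$ is the largest $d$ for which there is a $\Lambda\otimes R$-module $L$, finitely generated and projective over $R=k[T_1,\dots,T_d]$, with the following property. For a dense set of maximal ideals $\alpha$, the functor $L\otimes_R-$ is nonzero on $\operatorname{Ext}^d$ between finite length $R_\alpha$-modules.

### Previously known results

Auslander [A] introduced the invariant, and Iyama [I] proved it finite. Rouquier [Rq1] showed that it equals $n+1$ for the exterior algebra on $n$ generators, and for $k(\mathbb Z/2)^n$ in characteristic $2$. Oppermann [O2] proved
$$\operatorname{Odim}\Lambda+2\le\operatorname{repdim}\Lambda$$
for non-semisimple $\Lambda$. Ringel [R] proved equality for tensor products of representation-infinite bipartite path algebras. He asked whether equality always holds, calling this "a formidable extension" of the second Brauer–Thrall conjecture.

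All methods I know for proving lower bounds above three, including [Rq1, KK, O1, O2, B, BIKO], bound a weaker invariant: the dimension of a derived or stable category, or the weak resolution dimension. Consequently they cannot give more than
$$\min\{\operatorname{gldim}\Lambda+2,\ \operatorname{LL}(\Lambda)+1\}.\tag{1}$$

Derived equivalences preserve the representation dimension of self-injective algebras [X2]. Piecewise hereditary algebras have representation dimension at most $3$ [HU].

For a finite group of $p$-rank $n$ in characteristic $p$, the best general lower bound I know is $n+1$ [O1]. The same holds for artinian complete intersections of codimension $n$ (Avramov–Iyengar, [B], [BIKO]). For $k[x_1,\dots,x_n]/(x_1^{a_1},\dots,x_n^{a_n})$, Xi [X1] gives the upper bound $2n$. I know of no previous determination of $\operatorname{repdim}k(\mathbb Z/p)^n$ for odd $p$ and $n\ge2$.

Attributions and novelty statements are from memory, since I had no access to the literature.

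### New results

**Theorem A.** *For every $d\ge1$ there are algebras $\Lambda,\Lambda'$ of global dimension at most $3$, derived equivalent by a tilting complex with at most three nonzero terms, such that*
$$\operatorname{repdim}\Lambda\ge d+2,\qquad \operatorname{repdim}\Lambda'\le7 .$$

Here $\operatorname{Odim}\Lambda\le3$, because $\operatorname{Ext}^4_\Lambda=0$. So Ringel's question has a negative answer. Indeed, no function of the Oppermann dimension, global dimension, weak resolution dimension or dimension of the derived category bounds the representation dimension.

The other term in (1) can also be exceeded, by a familiar algebra.

**Theorem B.** *Let $\ell\ge2$, and let $\Lambda$ be the even part of the exterior algebra of $k^{2\ell-1}$. Then $\Lambda$ is commutative and local, and*
$$\operatorname{LL}(\Lambda)=\ell,\qquad \operatorname{Odim}\Lambda\le\ell-1,\qquad \operatorname{repdim}\Lambda=2\ell-1 .$$

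For $\ell=3$ this is a $16$-dimensional counterexample to Ringel's equality, with radical cube zero.

**Theorem C.** *Let $n\ge1$.*

1. *If $f_1,\dots,f_n$ is a regular sequence in $(x_1,\dots,x_n)^{2n}\subset k[[x_1,\dots,x_n]]$, then the quotient algebra has representation dimension at least $2n$.*
2. *If $\Lambda=k[x_1,\dots,x_n]/(x_1^{a_1},\dots,x_n^{a_n})$ with all $a_i\ge2n$, then $\operatorname{repdim}\Lambda=2n$. If $k$ is infinite, its stable module category has Rouquier dimension $2n-2$.*
3. *If $\operatorname{char}k=p$ and $G$ is a finite group of $p$-rank $n$, then*
$$\operatorname{repdim}kG\ge 2n+1-\lceil 2n/p\rceil .$$

*In particular, $\operatorname{repdim}k(\mathbb Z/p)^n=2n$ in characteristic $p\ge2n$.*

For elementary abelian groups, the bound in part 3 is sharp at both ends: for $p\ge2n$, and for $p=2$, where it is Rouquier's value.

Section 2 contains the common tool, a generic-fibre form of the ghost arguments of Rouquier and Oppermann. The new point for Theorems A and B is to apply it over an algebra acting on $\Lambda\oplus D\Lambda$, so that maps from injectives to projectives contribute. For Theorem C, we combine the parameters of the support variety with a second, independent set of parameters.

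## 2. A lower bound that uses the injective modules

Let $K=k(t_1,\dots,t_r)$ be a rational function field, and write $N_K=N\otimes_kK$. Let $A$ be a $k$-algebra. Call an $A_K$-module *constant* if it is a direct summand of $N_K$ for some $A$-module $N$.

Let $\partial$ be one of the partial derivatives of $K$, and let $X$ be an $A_K$-module. Let $J_\partial X$ be the $A$-module $X\oplus X$, with $K$ acting by
$$\lambda(x,y)=(\lambda x+\partial(\lambda)y,\ \lambda y).$$
There is a functorial exact sequence of $A_K$-modules
$$0\to X\to J_\partial X\to X\to0 .$$
Its class $a_\partial(X)\in\operatorname{Ext}^1_{A_K}(X,X)$ is the Atiyah, or Kodaira–Spencer, class.

Applied to complexes, this construction gives a natural transformation $a_\partial:\mathrm{id}\to[1]$ on $D^b(A_K)$, compatible with the shift up to sign. Hence the $a_\partial$ commute up to sign with all Ext classes, and with each other.

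A *monomial of degree $q$* is a product of $q$ of the $a_\partial$. Monomials are preserved by restriction along homomorphisms of $k$-algebras. A monomial that vanishes on $X$ vanishes on every direct summand of $X$.

**Lemma 2.1.**

(a) *Each $a_\partial$ vanishes on constant modules.*

(b) *If a monomial $\alpha$ vanishes on one term of a short exact sequence, and a monomial $\beta$ vanishes on another, then $\beta\alpha$ vanishes on the third.*

(c) *Let $(G,\delta)$ be a projective resolution of $X$ with terms $G_i=(P_i)_K$. Let $\partial\delta$ denote the coefficientwise derivative of $\delta$. Then $a_{\partial_1}\cdots a_{\partial_q}(X)$ is represented, up to sign, by*
$$G_q\xrightarrow{(\partial_1\delta)\cdots(\partial_q\delta)}G_0\longrightarrow X .$$

*Proof.* On $N_K$ put $\nabla=1\otimes\partial$. Then $y\mapsto(\nabla y,y)$ is an $A_K$-linear section of $J_\partial N_K\to N_K$. This proves (a).

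These sections split $0\to G\to J_\partial G\to G\to0$ degreewise. The connecting chain map is $\pm(\nabla\delta-\delta\nabla)=\pm\partial\delta$, which proves (c).

For (b), rotate the associated triangle to the form $X'\to X\to X''\to X'[1]$, with $X$ the third term. After interchanging $\alpha$ and $\beta$ if necessary, $\alpha(X'')=0$ and $\beta(X')=0$. By naturality, $\alpha(X):X\to X[i]$ factors through $X'[i]\to X[i]$. By naturality again, composing the latter map with $\beta$ gives zero. ∎

**Proposition 2.2.** *Let $Q$ be an $A$-$\Lambda$-bimodule with $Q_\Lambda\in\operatorname{add}(\Lambda\oplus D\Lambda)$, and put*
$$\Phi=\operatorname{Hom}_{\Lambda_K}(Q_K,-):\operatorname{mod}\Lambda_K\to\operatorname{mod}A_K .$$
*If a monomial of degree $q\ge1$ is nonzero on some $\Phi(X)$, then $\operatorname{repdim}\Lambda\ge q+2$.*

*Proof.* Suppose that $M$ is a generator-cogenerator and that $\Gamma=\operatorname{End}(M)$ has global dimension at most $q+1$. Since $K/k$ is purely transcendental, $(\Gamma/\operatorname{rad}\Gamma)_K$ is semisimple. Hence $\operatorname{gldim}\Gamma_K\le q+1$.

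An injective copresentation of $X$ shows that $\operatorname{Hom}(M_K,X)$ is the kernel of a map between projective $\Gamma_K$-modules. Its projective dimension is therefore at most $q-1$. So there is a complex
$$0\to M_{q-1}\to\dots\to M_0\to X\to0,\qquad M_i\in\operatorname{add}M_K,$$
which becomes exact under $\operatorname{Hom}(M_K,-)$.

Since $Q\in\operatorname{add}M$, the complex also becomes exact under $\Phi$. Each $\Phi(M_i)$ is constant, because $\Phi(M_K)=\operatorname{Hom}_\Lambda(Q,M)_K$. By Lemma 2.1(a), (b) and induction, every monomial of degree $q$ vanishes on $\Phi(X)$. This is a contradiction. ∎

## 3. Proof of Theorem A

### 3.1. The Beilinson algebra

Let $B$ be the path algebra of the quiver with vertices $0,\dots,d$ and arrows $x_0,\dots,x_d:j\to j+1$ for each $j<d$. Paths are composed from left to right. Let $\mathfrak a$ be the ideal generated by all commutativity relations $x_ix_j-x_jx_i$, and put $C=B/\mathfrak a$. Then $C$-modules are the graded $k[x_0,\dots,x_d]$-modules concentrated in degrees $0,\dots,d$.

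Take $K=k(t_1,\dots,t_d)$, $\partial_i=\partial/\partial t_i$ and $g_i=x_i-t_ix_0$. Let $Y$ be the truncation of $K[x_0,\dots,x_d]/(g_1,\dots,g_d)$ to degrees at most $d$. The truncated Koszul complex is a projective $C_K$-resolution of $Y$. Its differential is $\delta=\sum g_i\iota_i$, where the $\iota_i$ are the contractions, so $\partial_i\delta=-x_0\iota_i$.

The product of these $d$ derivatives sends the generator of the last term to $\pm x_0^d$, which is nonzero in $Y$. The Hom complex into $Y$ has zero differential, because every $g_i$ annihilates $Y$. By Lemma 2.1(c),
$$a_{\partial_1}\cdots a_{\partial_d}(Y)\ne0\quad\text{in }\operatorname{Ext}^d_{C_K}(Y,Y).\tag{2}$$
This is the familiar source of lower bounds for $C$ [KK, O2]. We now transfer it to an algebra of small global dimension.

### 3.2. An auxiliary algebra

Put
$$A=\begin{pmatrix}B&\mathfrak a\\ B&B\end{pmatrix},\qquad e=\begin{pmatrix}0&0\\0&1\end{pmatrix}.$$
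Then
$$AeA=\begin{pmatrix}\mathfrak a&\mathfrak a\\ B&B\end{pmatrix},\qquad A/AeA=C.$$
As a right module, $AeA\cong(\mathfrak a\oplus B)\otimes_BeA$. This lies in $\operatorname{add}eA$, because $B$ is hereditary.

For a $C$-module $Z$ we have $\operatorname{Hom}_A(eA,Z)=0$. The resolution $0\to AeA\to A\to C\to0$ therefore gives $\operatorname{Ext}^{>0}_A(C,Z)=0$. So projective $C$-resolutions compute $\operatorname{Ext}_A(-,Z)$, and restriction along $A\to C$ is bijective on all Ext groups. (This is the standard argument for stratifying ideals.)

The same holds over $K$. Thus the class (2) remains nonzero over $A_K$.

### 3.3. The algebra $\Lambda$

We use the standard inequality
$$\operatorname{gldim}\begin{pmatrix}H&U\\0&E\end{pmatrix}\le\operatorname{gldim}H+\operatorname{gldim}E+1.\tag{3}$$
Define
$$\Lambda=\begin{pmatrix}B&0&DC\\0&B&D\mathfrak a\\0&0&B\end{pmatrix}.$$
Applying (3) with $H=B\times B$, $U=DC\oplus D\mathfrak a$ and $E=B$ gives $\operatorname{gldim}\Lambda\le3$.

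A $\Lambda$-module is a triple $(X_1,X_2,X_3)$ of $B$-modules together with maps
$$X_1\otimes_BDC\longrightarrow X_3\longleftarrow X_2\otimes_BD\mathfrak a .$$
The second row of $\Lambda$ is a projective module, and the dual of the third column is an injective module:
$$P=(0,B,D\mathfrak a),\qquad I=(C,\mathfrak a,DB).$$
Both structure maps of $I$ send $z\otimes\varphi$ to the functional $b\mapsto\varphi(bz)$. Left multiplication by $b\in B$ on all components defines endomorphisms $\lambda_b$ of $P$ and of $I$.

Define
$$u=(0,\ \text{inclusion},\ \text{restriction}):I\to P.$$
This respects the first structure map because $\mathfrak aC=0$. It respects the second because, for $z\in\mathfrak a$, the restriction of $b\mapsto\varphi(bz)$ to $\mathfrak a$ is $z\varphi$.

For $z\in\mathfrak a$, let $v_z:P\to I$ be the homomorphism sending the generator $1\in B$ to $z$. Its second component is $b\mapsto zb$. Its third is $\varphi\mapsto(b\mapsto\varphi(bz))$. These formulas give
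$$u\lambda_b=\lambda_bu,\qquad \lambda_bv_z\lambda_{b'}=v_{bzb'},\qquad uv_z=\lambda_z,\qquad v_zu=\lambda_z .$$
On the first component, the last identity again uses $\mathfrak aC=0$. Hence
$$\begin{pmatrix}b_1&z\\ b_2&b_3\end{pmatrix}\longmapsto\begin{pmatrix}\lambda_{b_1}&v_z\\ \lambda_{b_2}u&\lambda_{b_3}\end{pmatrix}$$
is an algebra homomorphism $A\to\operatorname{End}_\Lambda(I\oplus P)$.

Take $Q=I\oplus P$ and the $\Lambda_K$-module $X=(Y,0,0)$. Then
$$\operatorname{Hom}(P_K,X)=0,\qquad \operatorname{Hom}(I_K,X)=\operatorname{Hom}_{B_K}(C_K,Y)=Y.$$
So $\Phi(X)$ is $Y$, with $A$ acting through $A\to C$. By §3.2 and Proposition 2.2,
$$\operatorname{repdim}\Lambda\ge d+2.$$

### 3.4. The derived equivalent algebra

With $H$ and $U$ as above, put
$$\Lambda'=\begin{pmatrix}B&DU\\0&H\end{pmatrix},\qquad DU=C\oplus\mathfrak a .$$
By (3), $\operatorname{gldim}\Lambda'\le3$. The derived equivalence with $\Lambda$ is a case of Ladkani's theorem [L]. We verify it directly.

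Write $\Lambda$-modules as pairs $(X_H,X_B)$, and put $T_1=(0,DB)[1]$ and $T_2=(H,0)$. We have an exact sequence
$$0\to(0,U)\to(H,U)\to T_2\to0$$
with projective middle term. Also $\operatorname{RHom}_\Lambda((0,Z),X)=\operatorname{RHom}_B(Z,X_B)$. It follows that
$$\operatorname{REnd}(T_1)=B,\qquad \operatorname{REnd}(T_2)=H,$$
$$\operatorname{RHom}(T_1,T_2)=0,\qquad \operatorname{RHom}(T_2,T_1)=\operatorname{RHom}_B(U,DB)=DU,$$
all concentrated in degree zero.

Since $DB$ generates $D^b(B)$, the object $T_1\oplus T_2$ generates $D^b(\Lambda)$. It is therefore a tilting complex with endomorphism algebra $\Lambda'$. As $B$ is hereditary, it has a projective resolution in degrees $-2,-1,0$.

We claim that $\operatorname{Hom}_{\Lambda'}(D\Lambda',\Lambda')=0$. First we show
$$\operatorname{Hom}_B(DB,B)=\operatorname{Hom}_B(DB,C)=\operatorname{Hom}_B(DC,B)=0.\tag{4}$$
Over $B$, quotients of injectives are injective. For the first two equalities it is thus enough that none of the indecomposable modules $e_jB$, $e_jC$ is injective. Every nonzero injective is nonzero at vertex $0$, which excludes $j>0$. For $j=0$, the component at vertex $d$ has dimension at least two, so the socle is not simple. The third equality is dual to the second for left modules, and the pair $(B,C)$ is isomorphic to its opposite.

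The two components of a map $D\Lambda'\to\Lambda'$ lie in
$$\operatorname{Hom}_B(DB\oplus DC\oplus D\mathfrak a,\ B)\quad\text{and}\quad \operatorname{Hom}_H(DH,\ C\oplus\mathfrak a\oplus H).$$
Both groups vanish by (4), because $\mathfrak a\subset B$ and $D\mathfrak a$ is a quotient of $DB$. This proves the claim.

Consequently $\operatorname{End}(\Lambda'\oplus D\Lambda')$ is a triangular matrix algebra with both diagonal entries $\Lambda'$. By (3), its global dimension is at most $7$. ∎

## 4. Proof of Theorem B

Put $n=2\ell-1$. Let $V$ have basis $e_0,\dots,e_{n-1}$, and let
$$T=\textstyle\bigwedge V,\qquad \Lambda=T^{\rm ev},\qquad \omega=T^{\rm odd}.$$
The algebra $\Lambda$ is commutative and local. Its radical $\mathfrak m$ satisfies $\mathfrak m^j=\bigoplus_{i\ge j}\bigwedge^{2i}V$, so $\operatorname{LL}(\Lambda)=\ell$.

Since $n$ is odd, taking the top coefficient of a product gives a perfect pairing $\Lambda\times\omega\to k$. Hence
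$$\omega\cong D\Lambda,\qquad T_\Lambda\cong\Lambda\oplus D\Lambda.$$

### 4.1. The lower bound

We use Proposition 2.2 with $A=Q=T$. Let $K=k(t_1,\dots,t_{n-1})$ and
$$v=e_0+\sum t_ie_i,\qquad Y=T_K/vT_K .$$
The module $Y$ has a free resolution in which every differential is left multiplication by $v$. The Hom complex into $Y$ has zero differential. By Lemma 2.1(c), $a_{\partial_1}\cdots a_{\partial_{n-1}}(Y)$ is represented by $\pm e_1\cdots e_{n-1}\in Y$, so it is nonzero.

Take $X=Y^{\rm ev}$. Consider the homomorphism of $\mathbb Z/2$-graded $T_K$-modules
$$\eta:Y\to\Phi(X)=\operatorname{Hom}_{\Lambda_K}(T_K,X),\qquad \eta(y)(b)=(yb)^{\rm ev}.$$
The socle of $Y$ is spanned by the even element $e_1\cdots e_{n-1}$, so $\eta$ is injective.

In even degree, $\eta$ is the isomorphism $X\to\operatorname{Hom}_{\Lambda_K}(\Lambda_K,X)$. Thus its cokernel is concentrated in odd degree, and is therefore annihilated by $V$. In particular, the cokernel is constant.

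If $a_{\partial_1}\cdots a_{\partial_{n-2}}$ vanished on $\Phi(X)$, Lemma 2.1(b) would give $a_{\partial_1}\cdots a_{\partial_{n-1}}(Y)=0$. So it does not vanish, and Proposition 2.2 gives $\operatorname{repdim}\Lambda\ge n$.

### 4.2. The upper bound

We follow the method of Iyama and Ringel ([I], [R, 8.2]). Put $\Lambda_j=\Lambda/\mathfrak m^j$ and $\omega_j=\omega/\omega\mathfrak m^j$.

Let $j\ge2$, and let $f\in\operatorname{End}(\omega_j)$ induce $\bar f$ on the top $V$. For $w,w'\in V$, the relation $w\cdot(ww')=0$ gives $\bar f(w)\wedge w\wedge w'=0$. Since $n\ge3$, every nonzero $w$ is an eigenvector of $\bar f$, so $\bar f$ is scalar. Hence $\omega_j$ is indecomposable, and its non-invertible endomorphisms have image in its radical.

Let $M_1,\dots,M_n$ be the pairwise non-isomorphic indecomposable modules
$$\Lambda_1,\ \Lambda_2,\ \omega_2,\ \Lambda_3,\ \omega_3,\ \dots,\ \Lambda_\ell,\ \omega_\ell ,$$
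in this order. Their sum $M$ is a generator-cogenerator. If $M_i$ has Loewy length $j$, put $M_i'=M_i/M_i\mathfrak m^{j-1}$. This is a direct sum of earlier modules in the list, since $\omega_1\cong\Lambda_1^n$.

*Every non-isomorphism $f:M_i\to M_h$ with $h\le i$ factors through $M'_i$.* This is clear if $M_h$ has Loewy length less than $j$. Otherwise it suffices to show that $f$ has image in the radical. If $M_h=\omega_j$, then $h=i$, and this was shown above. If $M_h=\Lambda_j$, a map with image outside the radical is surjective. It then splits as a map of $\Lambda_j$-modules, and so is an isomorphism.

Let $S_i$ be the simple top of the projective left $\operatorname{End}(M)$-module $\operatorname{Hom}(M_i,M)$. Define $\Delta_i$ by
$$0\to\operatorname{Hom}(M_i',M)\to\operatorname{Hom}(M_i,M)\to\Delta_i\to0 .$$
Then $\operatorname{pd}\Delta_i\le1$, and the top of $\Delta_i$ is $S_i$. By the previous paragraph, its radical has only composition factors $S_h$ with $h>i$. Descending induction gives $\operatorname{pd}S_i\le n-i+1$. Hence $\operatorname{repdim}\Lambda\le n$.

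### 4.3. The Oppermann dimension

The bound $\operatorname{Odim}\Lambda\le\ell-1$ follows from [O2]. Here is a direct proof.

Let $L$ be a lattice over $R=k[T_1,\dots,T_d]$ with $d\ge\ell$. Invert a nonzero $h\in R$ so that all layers $L\mathfrak m^j/L\mathfrak m^{j+1}$ become free. Let $\alpha$ be a maximal ideal not containing $h$. Every degree $d$ Ext class between finite length $R_\alpha$-modules is a product $\xi_d\cdots\xi_1$, with $\xi_j\in\operatorname{Ext}^1(N_{j-1},N_j)$ and all $N_j$ of finite length.

Tensoring $\xi_j$ with a layer gives a sequence of semisimple $\Lambda$-modules, which splits. By naturality and induction, $L\otimes(\xi_j\cdots\xi_1)$ factors through $(L\mathfrak m^j\otimes N_j)[j]$. It therefore vanishes for $j=\ell$. So the required nonvanishing can occur only at maximal ideals containing $h$, and these are not dense. ∎

## 5. Proof of Theorem C

For $n=1$ the assertions follow from Auslander's results and finite representation type. Assume $n\ge2$.

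We use Eisenbud's matrix factorizations, in the Koszul form of Buchweitz–Greuel–Schreyer. We also use the generic hypersurface, familiar from the theory of support varieties.

### 5.1. Two independent sets of parameters

**Proposition 5.1.** *Let $S$ be a commutative $k$-algebra, possibly infinite-dimensional. Let $f_1,\dots,f_c$, with $c\ge1$, be a sequence that is regular in every order, and assume $\Lambda=S/(f_1,\dots,f_c)$ is finite-dimensional. Put*
$$K=k(s_2,\dots,s_c,t_1,\dots,t_r),\qquad W=f_1+s_2f_2+\dots+s_cf_c .$$
*Suppose that $W=\sum_{j=1}^mg_jh_j$ in $S_K$, with $m\ge r$, and that*
$$\Delta:=\det\left(\frac{\partial g_j}{\partial t_i}\right)_{1\le i,j\le r}\notin J:=(g_1,\dots,g_m,h_1,\dots,h_m).$$
*If $q=r+c-1\ge1$, then a monomial of degree $q$ is nonzero on some $\Lambda_K$-module $X$ with a $2$-periodic free resolution. In particular,*
$$\operatorname{repdim}\Lambda\ge r+c+1 .$$

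*Proof.* Let $F=\bigwedge(S_K^m)$, graded by parity, and let $e_1,\dots,e_m$ be the standard basis of $S_K^m$. Put
$$\delta=\sum_j\bigl(g_j\iota_j+h_j\,e_j\wedge-\bigr),\qquad\text{so that }\delta^2=W .$$
Then $\mathcal E=\operatorname{End}_{S_K}(F)$ is a differential $\mathbb Z/2$-graded algebra, with $\mathsf d\varphi=\delta\varphi-(-1)^{|\varphi|}\varphi\delta$. Put $\tau_i=\partial\delta/\partial t_i$ and $\sigma_i=\partial\delta/\partial s_i$. Differentiating $\delta^2=W$ gives
$$\mathsf d\tau_i=0,\qquad \mathsf d\sigma_i=f_i .$$

*Step 1: the cycle $\psi_1=\tau_1\cdots\tau_r$ is not a boundary.* Consider its matrix entry from $e_1\wedge\dots\wedge e_r$ to $1$. Only contractions contribute, so this entry is $\pm\Delta$. Every entry of a boundary lies in $J$, because every entry of $\delta$ does. Since $\Delta\notin J$, the claim follows.

*Step 2: adding the $s$-directions.* Put $\mathcal E_i=\mathcal E/(f_2,\dots,f_i)\mathcal E$, so that $\mathcal E_1=\mathcal E$, and put $\psi_i=\sigma_i\psi_{i-1}$. We show by induction that $\psi_i$ is a cycle but not a boundary in $\mathcal E_i$.

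In $\mathcal E_{i-1}$ we have $\mathsf d\psi_i=f_i\psi_{i-1}$, so $\psi_i$ is a cycle in $\mathcal E_i$. Suppose that $\psi_i=\mathsf d\chi+f_i\chi'$ in $\mathcal E_{i-1}$. Applying $\mathsf d$ gives $f_i\psi_{i-1}=f_i\,\mathsf d\chi'$. Since $f_i$ is a non-zero-divisor on $\mathcal E_{i-1}$, we get $\psi_{i-1}=\mathsf d\chi'$, a contradiction.

*Step 3: passing to $\Lambda_K$.* Put $\bar S=S_K/(f_2,\dots,f_c)$. For $i\in\mathbb Z$, let $F_i$ be the part of $F\otimes_{S_K}\bar S$ of parity $i$. On these modules $\delta^2=f_1$, so $\delta$ is injective.

The periodic complex with terms $G_i=F_i/f_1F_i$ is exact: if $\delta x=f_1y=\delta^2y$, then $x=\delta y$. It therefore gives a free $\Lambda_K$-resolution of $X=F_0/\delta F_1$. By Lemma 2.1(c), the product of all $q$ Atiyah classes of $X$ is represented by $\pm\psi_c:G_q\to G_0\to X$.

Suppose this cocycle is a coboundary. Since the $F_i$ are free over $\bar S$, there are maps $\chi_0:F_{q-1}\to F_0$ and $\chi_1:F_q\to F_1$ with
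$$\psi_c|_{F_q}=\chi_0\delta+\delta\chi_1 .$$
Define $\chi\in\mathcal E_c$ to be $\chi_1$ on $F_q$ and $(-1)^q\chi_0$ on $F_{q-1}$. Then $\varphi=\psi_c-\mathsf d\chi$ is a cycle vanishing on $F_q$. On $F_{q-1}$ we have $\delta\varphi=\pm\varphi\delta=0$, so $\varphi$ vanishes there too. Thus $\psi_c=\mathsf d\chi$, contradicting Step 2.

The last assertion is Proposition 2.2 with $A=Q=\Lambda$. ∎

### 5.2. Complete intersections

For part 1, take $S=k[[x_1,\dots,x_n]]$ with maximal ideal $\mathfrak n$. Take $c=n$, $r=n-1$ and
$$g_j=x_j-t_jx_n\quad(j<n),\qquad g_n=x_n^n .$$
The ideal $(g)=(g_1,\dots,g_n)$ contains $\mathfrak n^nS_K$, and $S_K/(g)=K[x_n]/(x_n^n)$.

Since $W\in\mathfrak n^{2n}S_K\subset(g)^2$, we can write $W=\sum g_jh_j$ with all $h_j\in(g)$. Then $J=(g)$ and $\Delta=(-x_n)^{n-1}\notin J$. Proposition 5.1 gives $\operatorname{repdim}\Lambda\ge2n$.

The matching upper bound in part 2 is Xi's [X1], whose argument works here over any field. Take
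$$M=\bigotimes_{i=1}^n\ \bigoplus_{j=1}^{a_i}k[x_i]/(x_i^j).$$
This is a generator-cogenerator. Its endomorphism algebra is a tensor product of $n$ Auslander algebras. Each factor has global dimension $2$ and one-dimensional simple modules. Tensoring the resolutions of simple modules gives $\operatorname{gldim}\operatorname{End}(M)\le2n$. Hence $\operatorname{repdim}\Lambda=2n$.

### 5.3. The stable category

Let $\Lambda$ be as in part 2, let $k$ be infinite, and put $q=2n-2$. We use two results of Rouquier.

- For non-semisimple self-injective $\Lambda$, one has $\dim\underline{\operatorname{mod}}\,\Lambda\le\operatorname{repdim}\Lambda-2$ [Rq1].
- The ghost lemma [Rq2]: a triangulated category has dimension at least $q$ if, for every object $Z$, there are $q$ composable maps with nonzero composite, each annihilated by all the functors $\operatorname{Hom}(Z[i],-)$.

The first gives the upper bound $q$. For the lower bound, fix a $\Lambda$-module $Z$.

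The doubly infinite periodic complex $G$ and the module $X$ of Proposition 5.1 are defined over some ring $R=k[s,t][1/h]$. Consider the three complexes
$$G_R,\qquad \operatorname{Hom}_\Lambda(Z,G_R),\qquad \operatorname{Hom}_{\Lambda\otimes R}(G_R,X_R).$$
They are periodic complexes of finitely generated $R$-modules. After inverting one more element, their terms, their homology and the cokernels of their differentials are all free. Their homology then commutes with specialization. We may also assume that the nonzero class of $\psi_c$ in the third complex has a coordinate that is a unit.

Each derivative $\partial\delta=\nabla\delta-\delta\nabla$ induces zero on the homology of the second complex, because it sends a cycle $z$ to $-\delta\nabla z$.

Now specialize at a $k$-point of $R$, which exists because $k$ is infinite. We obtain a complete resolution of a $\Lambda$-module $X_0$, and the second complex computes $\underline{\operatorname{Hom}}(Z,X_0[*])$. The $q$ specialized derivatives induce zero on these groups, and their composite is nonzero. The ghost lemma completes the proof of part 2.

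### 5.4. Finite groups

First let $\Lambda=k(\mathbb Z/p)^n=k[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$. Write $n=up+b$ with $1\le b\le p$. Partition the variables into $u$ blocks of size $p$ and one last block of size $b$.

Distinguish one variable in each block, calling these $y_1,\dots,y_u$ and $z$. There remain $r=n-u-1$ variables. For each remaining variable $x$, let $y(x)$ be the distinguished variable of its block, and put
$$g_x=x-t_x\,y(x).$$
The determinant in Proposition 5.1 is then
$$\Delta=\pm\,y_1^{p-1}\cdots y_u^{p-1}z^{b-1}.$$
Below, $s_x$ denotes the coefficient of $x^p$ in $W$.

*Case $2b>p$.* Take $S=k[x_1,\dots,x_n]/(y_1^p,\dots,y_u^p,z^p)$. Let the $f_i$ be the $p$-th powers of the remaining variables, so $c=r\ge1$. In $S_K$ we have $g_x^p=x^p$, and hence
$$W=\sum_xg_x\cdot s_xg_x^{p-1}.$$
Then $S_K/J=K[y_1,\dots,y_u,z]/(y_1^p,\dots,y_u^p,z^p)$, in which $\Delta\neq0$. The resulting bound is
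$$r+c+1=2n-2u-1=2n+1-\lceil2n/p\rceil .$$

*Case $2b\le p$.* Take $S=k[x_1,\dots,x_n]/(y_1^p,\dots,y_u^p)$, and also include $z^p$ among the $f_i$, so $c=r+1$. For some $\gamma\in K$,
$$W=\sum_xg_x\cdot s_xg_x^{p-1}+z^b\cdot\gamma z^{p-b}.$$
Since $p-b\ge b$, we have $S_K/J=K[y_1,\dots,y_u,z]/(y_1^p,\dots,y_u^p,z^b)$. Again $\Delta\ne0$ there. The resulting bound is
$$r+c+1=2n-2u=2n+1-\lceil2n/p\rceil .$$

In both cases, a monomial of degree $2n-1-\lceil2n/p\rceil\ge1$ is nonzero on some $\Lambda_K$-module $X$.

Finally, let $E\cong(\mathbb Z/p)^n$ be a subgroup of a finite group $G$. Apply Proposition 2.2 to $kG$, with $Q=kG$ and $A=kE$, so that $\Phi$ is restriction. The module $X$ is a direct summand of $\Phi(\operatorname{Ind}_E^GX)$, so the same monomial is nonzero there. This proves part 3. ∎

**Corollary 5.2.** *Let $k$ be algebraically closed of characteristic $p$, and suppose $1\le\lfloor N/p\rfloor\le p/2$. Then the symmetric group $S_N$ satisfies*
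$$\operatorname{repdim}kS_N=2\lfloor N/p\rfloor .$$

*Proof.* The $p$-rank of $S_N$ is $\lfloor N/p\rfloor$, so Theorem C gives the lower bound. Bergh and Erdmann [BE] proved $\operatorname{repdim}kS_N\le2\lfloor N/p\rfloor$ for $p\le N<p^2$. ∎

## 6. What is not settled here

I do not know whether the representation dimension is bounded on algebras of global dimension two, or on algebras of a fixed Loewy length $\ell\geq3$. I have not shown that the bound in Theorem C(3) is exact for $(\mathbb Z/p)^n$ when $2<p<2n$. The question whether every tame algebra has representation dimension at most three is not resolved by these results.
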